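\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\ST}{\mathbb{E}^{\mathrm{ST}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
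\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\renewcommand{\d}{\mathrm{d}}

\begin{document}
\title[Moments of Rankin--Selberg and triple product $L$--functions]{The fourth moment of Rankin--Selberg $L$--functions and the second moment of triple product $L$--functions in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\times g$ run over the Rankin--Selberg convolutions of conductor $q^2$, $q$ prime, of holomorphic newforms with fixed weights and trivial character. We prove an asymptotic formula with a power-saving error term for the fourth moment of $L(1/2,f\times g)$ when the weights exceed an absolute constant. For all weights at least $4$ we prove one for the second moment of $L(1/2,f\times g\times h)$, where $h$ is a fixed cusp form of level one. As an application, for balanced weights a positive harmonic proportion of these triple product $L$--functions have a simple central zero.
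\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction to the problem}
Let $q$ be an odd prime and fix even integers $k_1,k_2\ge4$. Throughout, $f$ and $g$ are normalised holomorphic newforms of weights $k_1$ and $k_2$, with trivial character and level dividing $q^2$. We study the conductor family
\[\mathcal F_q:=\{(f,g):\ L(s,f\times g)\text{ has conductor }q^2\}.\]
It has $\asymp q^3$ members and contains every pair of newforms of level $q$. We write $\E$ for the harmonic average over $\mathcal F_q$. At the central point our results read as follows.

\begin{theorem*}
There are absolute constants $k_0,\delta>0$ with the following properties. If $k_1,k_2\ge k_0$, then
\[\E\big[L(1/2,f\times g)^4\big]=P(\log q)+O(q^{-\delta})\]
for an explicit polynomial $P$ of degree $10$. If $k_1,k_2\geq4$ and $h$ is a fixed Hecke cusp form of level one for which the root number is $+1$, then for a constant $B_h$
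\[\E\big[L(1/2,f\times g\times h)^2\big]=\frac{120}{\pi^2}L(1,\Ad\,h)^3\log q+B_h+O(q^{-\delta}).\]
\end{theorem*}
The precise statements, with shifts, are Theorems \ref{T1} and \ref{T2}. The application to non-vanishing is Theorem \ref{T3}.

The second moment of $L(1/2,f\times g)$ with $g$ fixed was evaluated at prime level in \cite{KMV} and in the archimedean aspect in \cite{BH}. Dobrowolski \cite{Dob} treated arbitrary levels over number fields by the period method of \cite{MV}, and this was extended to $\GL(n)\times\GL(n)$ in \cite{DJN}. In \cite{HK} the second moment is evaluated when $f$ and $g$ have the same large weight, so that the conductor drops, as it does in $\mathcal F_q$. The moments in the theorem above have degree $16$, twice that of the second moment for $\GL(2)\times\GL(2)$.

For triple products, exact first moments were found in \cite{FW,Guan} and applied to non-vanishing. In the weight aspect, Li and Qi evaluate the second moment of the Asai $L$--function, which is the non-split analogue of $L(s,f\times g)$ \cite{LQ1}, and they study its twist by a fixed form in \cite{LQ2}. We know of no earlier asymptotic formula for either of our two moments.

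The results have limits. We work over $\Q$ with $q$ prime, and $\delta$ is very small. Both forms vary, and the family is too large to give subconvexity. We do not obtain an asymptotic formula for the subfamily of $\asymp q^2$ pairs of level exactly $q$.

\subsection{Overview of the proof}
The conductor of $f\times g$ divides $q^2$ exactly when $f$ and $g$ have the same local type at $q$. We multiply the Petersson formulae for a given type and sum over the types. Roughly, the off-diagonal term becomes
\[\frac1q\sum_{c_1\equiv\pm c_2\ (q)}\frac{S(\bar qn,\bar qn';c_1)\,S(\bar qn,\bar qn';c_2)}{c_1c_2},\qquad n,n'\le q^2,\quad c_1,c_2\ll q.\]
Even with square-root cancellation in both $n$ and $n'$, this is as large as the main term.

Write $c_1\mp c_2=qc$. If $c\ne0$, the two Kloosterman sums combine into $S(n,c^2n';c_1c_2)$. The sum over $n,n'$ is then an average of a product of two automorphic functions over Hecke points. We do not compute its limit. We only use that the limit is unchanged when one sum is lengthened and the other is shortened by the same factor. This invariance and the functional equation move the problem into a range where the diagonal term suffices.

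For the fourth moment the coefficients are divisor functions, and there are further main terms. There are four lengths. When they are all close to $q$, we show that each main term is killed by some directional derivative in their logarithms. A finite difference then moves the problem to a range with one short length, where a single Poisson summation evaluates it.

The argument was suggested by the restriction of Eisenstein series on $\mathrm{Sp}_4$ to the modular diagonal quotient surfaces of \cite{KS}, and by the isogeny diamonds of \cite{Kani}. Neither is used in the proofs.

\section{Notation and Preliminaries}
\subsection{Notations}
The letters $A$ and $\delta$ denote large and small positive absolute constants, which may change from line to line. Implied constants may depend on $k_1,k_2,\ve$, the fixed cusp forms, and bounds for the derivatives of test functions. \emph{Negligible} means $O(q^{-10})$. We put $\e(x)=e^{2\pi ix}$ and $\partial_z=z\,\partial/\partial z$. Every contour integral includes the factor $1/2\pi i$. In a sum $\sum^\flat$ all variables are positive integers coprime to $q$, and $(a,b)=1$. The exponent $\theta=7/64$ is admissible towards the Ramanujan conjecture \cite{Kim}.

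\subsection{Matrix groups}
Let $\mathrm G=\mathrm{PGL}_2$, $\mathbb X=\mathrm G(\Q)\backslash\mathrm G(\mathbb A)$, $\mathbf n(x)=\sm1x01$ and $\mathbf a(y)=\sm y001$. Let $K(N)\subset\mathrm G(\widehat\Z)$ be the principal congruence subgroup. We identify $\mathbb X/K(1)$ with $\SL_2(\Z)\backslash\SL_2(\R)$. The norm $\|\phi\|_{C^j}$ is the sum of the sup norms of the Lie derivatives of $\phi$ of order at most $j$.

\subsection{Automorphic representations}\label{reps}
We recall the classification of depth zero representations. The $K(q)$-fixed vectors in the local component of $f$ at $q$ contain exactly one irreducible representation $\rho_f$ of $\mathrm G(\mathbb F_q)$ of dimension greater than one. It occurs once, and $\dim\rho_f\in\{q-1,q,q+1\}$. Conversely, a generic representation with a $K(q)$-fixed vector has conductor dividing $q^2$.

The type $\rho_f$ is equivalent to the semisimplified restriction $\chi\oplus\chi^{-1}$ of the local parameter to inertia. Hence $f\times g$ has conductor $q^4$ if $\rho_f\not\simeq\rho_g$. Let $\mathcal F_q^+$ be the set of pairs with $\rho_f\simeq\rho_g$. It consists of $\mathcal F_q$ and $O(1)$ \emph{exceptional} pairs of conductor $1$. These are the pairs of level one forms and their simultaneous twists by the Legendre symbol.

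\subsection{Rankin--Selberg and triple product $L$--functions}
Let $h$ be a holomorphic or Maass Hecke cusp form for $\SL_2(\Z)$. Put
\[\Lambda(s)=q^s\gamma(s)L(\tfrac12+s,f\times g),\qquad\Lambda_h(s)=q^{2s}\gamma_h(s)L(\tfrac12+s,f\times g\times h).\]
Here $\gamma,\gamma_h$ are the archimedean factors at $\frac12+s$. They are holomorphic for $\Re s>-\frac12$, and
\[\gamma(s)=(2\pi)^{-2s}\,\Gamma\big(s+\tfrac{|k_1-k_2|+1}2\big)\Gamma\big(s+\tfrac{k_1+k_2-1}2\big).\]
By Rankin--Selberg theory and \cite{Ram}, $\Lambda_h$ is entire, and $\Lambda$ is entire except for simple poles at $\pm\frac12$ when $f=g$. On $\mathcal F_q$ we have
\[\Lambda(s)=\Lambda(-s),\qquad\Lambda_h(s)=\epsilon_h\Lambda_h(-s).\]
The sign $\epsilon_h$ is $-1$ if $h$ is holomorphic and the three weights are \emph{balanced}, meaning that each is less than the sum of the other two. Otherwise it is $+1$.

Write $\lambda(n,a,b)=\lambda_f(na^2)\lambda_g(nb^2)$. With a superscript $(q)$ removing the Euler factor at $q$, we have
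\begin{equation}\label{series}
L^{(q)}(s,f\times g\times h)=L^{(q)}(2s,\Ad\,h)\sumf_{n,a,b}\frac{\lambda_h(n)\lambda(n,a,b)}{(na^2b^2)^s}.
\end{equation}
Locally this is the decomposition into harmonic polynomials for $\mathrm O(4)\times\GL(2)$ \cite{KV,GW},
\[\Sym(V_4\otimes V_2)=\Sym(\Sym^2V_2)\otimes\bigoplus_{i\ge j\ge0}[i,j]\otimes\big(\Sym^{i-j}V_2\otimes{\det}^j\big).\]
The restriction of $[i,j]$ to $\SL_2\times\SL_2$ is $\Sym^{i+j}\boxtimes\Sym^{i-j}$, plus the same with the factors exchanged if $j>0$. The identity holds for all Satake parameters, so also when $h$ is an Eisenstein series.

\subsection{Spectral weight}
For $(f,g)\in\mathcal F_q^+$ of type $\rho$ put
\begin{equation}\label{weight}
\Omega(f,g)=\frac{\dim\rho}{q^2-1}\,\omega_f\omega_g,\qquad\omega_f=\frac{12\,\zeta^{(q)}(2)}{(k_1-1)\dim\rho\;L^{(q)}(1,\Ad f)},
\end{equation}
and define $\omega_g$ likewise. Thus
\[\Omega(f,g)=\frac{4\pi^4\,(1+O(1/q))}{(k_1-1)(k_2-1)\,q^3\,L(1,\Ad f)L(1,\Ad\,g)}.\]
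Let $\E$ and $\E^+$ be the sums with weight $\Omega$ over $\mathcal F_q$ and $\mathcal F_q^+$. Their total mass is $1+O(1/q)$ by Lemma \ref{trace}.

Let $\ST$ be the expectation when all $\lambda_f(p),\lambda_g(p)$ are replaced by independent Sato--Tate variables, extended by the unramified Hecke relations. The products $\lambda_f(m)\lambda_g(n)$ are orthonormal for $\ST$. The \emph{off-diagonal term} of $X$ is
\[\cO[X]:=\E^+[X]-\ST[X].\]

\subsection{Main Theorems}
For large $\Re s_i$ put
\[\cZ(\bs)=\ST\Big[\prod_{i=1}^4\Lambda(s_i)\Big]=\mathcal A(\bs)\prod_{i}q^{s_i}\gamma(s_i)\prod_{i\le j}\zeta(1+s_i+s_j).\]
Terms of odd degree in the local factors have expectation zero. So the Euler product $\mathcal A$ converges absolutely for $\Re s_i>-\frac14$.

\begin{theorem}\label{T1}
There are absolute $k_0,\delta>0$ such that for $k_1,k_2\ge k_0$ and $|\Re s_i|\le\delta$
\[\E\Big[\prod_{i=1}^4\Lambda(s_i)\Big]=\cP(\bs)+O(q^{-\delta}),\qquad\cP(\bs):=\sum_{e_i=\pm1}\cZ(e_1s_1,\dots,e_4s_4).\]
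\end{theorem}

Next let $h,h'$ be Hecke cusp forms of level one. Let $\ell=\ell_1\ell_2$ be a square, and put $\lambda_\ell=\lambda_f(\ell_1)\lambda_g(\ell_2)$ and $\cZ_\ell(s,s')=\ST[\Lambda_h(s)\Lambda_{h'}(s')\lambda_\ell]$. By \eqref{series},
\begin{multline*}
\cZ_1(s,s')=q^{2s+2s'}\gamma_h(s)\gamma_{h'}(s')L(1+2s,\Ad\,h)L(1+2s',\Ad\,h')\\
\times L(1+s+s',h\times h')\frac{\zeta(2+2s+2s')}{\zeta(4+4s+4s')}.
\end{multline*}
The quotient $\cZ_\ell/\cZ_1$ is a product over $p\mid\ell$. It is holomorphic and $O(\ell^\ve)$ for $\Re s,\Re s'\ge-\frac15$.

\begin{theorem}\label{T2}
There is an absolute $\delta>0$ such that for $k_1,k_2\ge4$, $\ell\le q^\delta$ and $|\Re s|,|\Re s'|\le\delta$
\[\E\big[\Lambda_h(s)\Lambda_{h'}(s')\lambda_\ell\big]=\cP_\ell(s,s')+O(q^{-\delta}),\]
where
\[\cP_\ell(s,s'):=\cZ_\ell(s,s')+\epsilon_h\cZ_\ell(-s,s')+\epsilon_{h'}\cZ_\ell(s,-s')+\epsilon_h\epsilon_{h'}\cZ_\ell(-s,-s').\]
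\end{theorem}

\begin{theorem}\label{T3}
Let $k_1,k_2\geq4$ and define $j\in\{0,1\}$ by $\epsilon_h=(-1)^j$. For large $q$,
\[\E\big[\mathbf 1\{L^{(j)}(1/2,f\times g\times h)\ne0\}\big]\gg1.\]
In particular, for balanced weights a positive harmonic proportion of the central zeros are simple.
\end{theorem}

\begin{remark}
The functions $\cP$ and $\cP_\ell$ are holomorphic when the real parts lie in $[-\frac15,\frac15]$. Indeed, each possible pole is simple and lies on the mirror of a reflection that preserves the function. They are the main terms predicted in \cite{CFKRS}.
\end{remark}

\begin{remark}
Setting the shifts to zero gives the theorem of the introduction. The leading coefficient of $P$ is $\mathcal A(\mathbf 0)/4725$. For $h\ne h'$ with $\epsilon_h=\epsilon_{h'}=1$, the mixed moment of the two central values tends to
\[60\pi^{-2}L(1,\Ad\,h)L(1,\Ad\,h')L(1,h\times h')\neq0.\]
So for every large $q$ they are simultaneously non-zero for some $(f,g)\in\mathcal F_q$.
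\end{remark}

\section{Proof of the Main Theorems}
\subsection{Set-up}
A \emph{standard sum} attached to $h$ is
\[S(x)=\sumf_{n,a,b}\mathfrak c(a,b)\lambda_h(n/r)\frac{\lambda(n,a,b)}{ab\sqrt n}V\Big(\frac{na^2b^2}{xq^2}\Big).\]
Here $|\mathfrak c(a,b)|\le1$, $r$ is a positive integer, $\lambda_h(n/r)=0$ unless $r\mid n$, and $\partial_z^jV(z)\ll_{j,B}\min(z^{1/3},z^{-B})$ for all $j,B$. The next two propositions are proved in Section \ref{off}.

\begin{proposition}\label{cusp}
Let $S,S'$ be standard sums attached to $h,h'$.
\begin{enumerate}
\item[(i)] For all $x,x'>0$ we have $\cO[S(x)S'(x')]\ll q^\ve(xx')^{1/4}(1+x+x')^A$.
\item[(ii)] If $r,r',x^{\pm1},x'^{\pm1}\le R\le q^\delta$, then $(\partial_x-\partial_{x'})\cO[S(x)S'(x')]\ll R^Aq^{-\delta}$.
\end{enumerate}
\end{proposition}

For a function $W$ on $(0,\infty)^4$ and $\bx=(x_1,\dots,x_4)$ put
\begin{multline*}
\Sigma_W(\bx)=\sumf_{n_1,n_2,a,b}\ \sumf_{n_3,n_4,a',b'}\frac{\lambda(n_1n_2,a,b)\lambda(n_3n_4,a',b')}{aba'b'\sqrt{n_1n_2n_3n_4}}\\
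\times W\Big(\frac{n_1ab}{qx_1},\frac{n_2ab}{qx_2},\frac{n_3a'b'}{qx_3},\frac{n_4a'b'}{qx_4}\Big).
\end{multline*}
Define the polynomials
\[H_0(\bs)=\prod_{i\le j}(s_i+s_j),\qquad H_1(\bs)=(s_1+s_2-s_3-s_4)\prod_{i<j}(s_i-s_j).\]

\begin{proposition}\label{corner}
Let $W$ be smooth and supported in $[\frac12,2]^4$. If $x_i^{\pm1}\le R\le q^\delta$ for all $i$, then $\cO[\Sigma_{H_1(\partial)W}(\bx)]\ll R^Aq^{-\delta}$.
\end{proposition}

\subsection{Calculations for the triple product}\label{triple}
Put $S_h(x)=\int\Lambda_h(s)x^s\,\d s$. On $\mathcal F_q$ we have $S_h(x)=\epsilon_hS_h(1/x)$, and for the exceptional pairs $S_h(x)\ll1$. Let $S_h^\flat$ be the standard sum with $\mathfrak c=r=1$ and
\[V(z)=\int\gamma_h(s)L(1+2s,\Ad\,h)z^{-s}\,\d s.\]
By \eqref{series} and Deligne's bound,
\[S_h(x)=S_h^\flat(x)+\sum_{j\ge1}O(q^{-j/3})\,S_h^\flat(x/q^j).\]
Proposition \ref{cusp}(i) and the Rankin--Selberg bound give $\E^+|S_h^\flat(x)|^2\ll q^\ve(1+x)^A$. By Cauchy--Schwarz, in the moments below we may therefore replace $\E,S_h,S_{h'}$ by $\E^+,S_h^\flat,S_{h'}^\flat$. The cost is $O(q^{-1/4}(1+x+x')^A)$. The same holds for $\ST$.

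The product $\lambda_\ell S_h^\flat(x)$ is a linear combination of standard sums $S(\kappa x)$, in which $r$, $\kappa^{\pm1}$ and the total size of the coefficients are $O(\ell^A)$ and independent of $x$. To see this, expand by the Hecke relations, with divisors $d_1\mid(\ell_1,na^2)$ and $d_2\mid(\ell_2,nb^2)$. Fix $d_1$, $d_2$, $(a,\ell^2)$ and $(b,\ell^2)$. Since $\ell$ is a square, the resulting product of eigenvalues is $\lambda(n^*,a^*,b^*)$, where $n^*/n$, $a^*/a$ and $b^*/b$ are fixed rationals of height $O(\ell^A)$. The condition on $n$ has the form $m\mid n$, and it is removed by
\begin{equation}\label{hecke}
\mathbf 1_{m\mid n}\lambda_h(n)=\sum_{l\mid m}\mu(l)\lambda_h(m/l)\lambda_h(n/ml).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\cB(x,x')=\E[S_h(x)S_{h'}(x')\lambda_\ell]$. Let $\cD(x,x')$ be the same expression with $\ST$, so that $\cD=\iint\cZ_\ell(s,s')x^sx'^{s'}\d s\,\d s'$ on lines with $\Re(s+s')>0$. The residue of $\cZ_\ell$ at $s'=-s$ is zero if $h\ne h'$ and is even in $s$ if $h=h'$. Shifting contours gives
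\begin{equation}\label{D}
\cD(x,x')=\cR(x/x')+O\big(\ell^\ve q^{2\sigma+2\sigma'}x^\sigma x'^{\sigma'}\big),\qquad\cR(z)=\cR(1/z)\ll\ell^\ve z^{1/5},
\end{equation}
for fixed $\sigma,\sigma'\in[-\frac15,\frac15]$ with $\sigma+\sigma'<0$.

Let $\widehat\cP_\ell(x,x')=\iint\cP_\ell(s,s')x^sx'^{s'}\d s\,\d s'$, and suppose that $x,x'\le1$. On the lines $(\frac1{10},\frac15)$ the four terms give $\cD(x,x')$, $\epsilon_h\cD(1/x,x')$ and two terms of size $O(\ell^\ve q^{-1/5})$. Applying \eqref{D} to the second with $(\sigma,\sigma')=(-\frac15,\frac1{10})$, we get
\[\widehat\cP_\ell(x,x')=\cD(x,x')+\epsilon_h\cR(xx')+O(\ell^\ve q^{-1/5}).\]

Fix a small absolute $\eta>0$, and write $\approx$ for equality up to $O(\ell^Aq^{-\eta/5})$. We claim that
\[(\cB-\cD)(x,x')\approx\epsilon_h\cR(xx')\qquad(x,x'\le1).\]
If $xx'\le q^{-\eta}$, both sides are $\approx0$ by Proposition \ref{cusp}(i) and \eqref{D}. Otherwise put $X=q^{2\eta}$. Then
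\begin{align*}
(\cB-\cD)(x,x')&\approx(\cB-\cD)(Xx,x'/X)\approx\cB(Xx,x'/X)\\
&=\epsilon_h\cB\Big(\frac1{Xx},\frac{x'}X\Big)\approx\epsilon_h\cD\Big(\frac1{Xx},\frac{x'}X\Big)\approx\epsilon_h\cR(xx').
\end{align*}
The five steps use, in order, Proposition \ref{cusp}(ii), \eqref{D}, the functional equation, Proposition \ref{cusp}(i) and \eqref{D}. This proves the claim.

Thus $\cB\approx\widehat\cP_\ell$ on $(0,1]^2$, and then everywhere, since both functions have the same symmetries. Both are also $O(q^A\min(x,1/x)^{1/10}\min(x',1/x')^{1/10})$. Interpolating between the two bounds and taking Mellin transforms proves the theorem.
\end{proof}

The constant $1$ is a standard sum with $x'=q^{-2}$ and $V$ supported near $1$. So Proposition \ref{cusp}(i) also gives $\E[S_h(x)\lambda_\ell]=\ST[S_h(x)\lambda_\ell]+O(\ell^Aq^{-1/4})$ for $x\le1$. Let $\cZ_\ell(s)$ be the continuation of $\ST[\Lambda_h(s)\lambda_\ell]$, which is holomorphic for $\Re s\ge-\frac15$. For $x\geq1$ its inverse Mellin transform is $O(\ell^\ve(q^2x)^{-1/5})$. The functional equation therefore yields, for $\ell\le q^\delta$ and $|\Re s|\le\delta$,
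\begin{equation}\label{first}
\E[\Lambda_h(s)\lambda_\ell]=\cZ_\ell(s)+\epsilon_h\cZ_\ell(-s)+O(q^{-\delta}).
\end{equation}

\subsection{Calculations for the fourth moment}\label{fourth}
Let $B$ be a large integer. In this subsection and in Section \ref{short} we multiply $\gamma(s)$ by the even polynomial $\prod_{j=0}^B((j+\frac12)^2-s^2)^2$. This does not affect the truth of Theorem \ref{T1}. Now $\gamma$ is holomorphic for $\Re s\ge-B$, and $\Lambda$ is entire. Put
\[S(x)=\int\Lambda(s)x^s\,\d s,\qquad\cB(\bx)=\E\Big[\prod_iS(x_i)\Big],\qquad\widehat\cP(\bx)=\int\cP(\bs)\prod_ix_i^{s_i}\,\d\bs.\]
Both $\cB$ and $\widehat\cP$ are invariant under permutations and under each $x_i\mapsto1/x_i$. For $0\le\sigma\le\frac1{10}$,
\begin{equation}\label{Pbound}
\widehat\cP(\bx)\ll q^{4\sigma+\ve}\prod_i\min(x_i,1/x_i)^\sigma.
\end{equation}
The function $\cB$ satisfies the same bound with $q^A$ in front. As before, it suffices to show that
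\[\mathfrak M:=\sup_\bx|\cB(\bx)-\widehat\cP(\bx)|\ll q^{-\delta}.\]

We use two approximations to $\cB$. The first is $\cB^\flat(\bx)=\E^+[\prod_iS^\flat(x_i)]$, where
\[S^\flat(x)=\sumf_n\frac{\lambda_f(n)\lambda_g(n)}{\sqrt n}V\Big(\frac n{qx}\Big),\qquad V(z)=\int_{(1)}\gamma(s)\zeta(1+2s)z^{-s}\,\d s.\]
The second is $\cB^\natural(\bx)=\E^+[\Sigma_{\mathcal V}(\bx)]$, where $\mathcal V$ is the inverse Mellin transform on $\Re s_i=1$ of
\[\zeta(1+s_1+s_2)\zeta(1+s_3+s_4)\prod_i\gamma(s_i)\zeta(1+2s_i).\]
Suppose that all $x_i\le R$, where $R\geq1$. Expanding the Euler factor at $q$ gives $S(x_i)=S^\flat(x_i)+O(Rq^{-1/2})$. The sum $\Sigma_{\mathcal V}$ is a product of two factors. By \eqref{series} for Eisenstein series, they differ from $S^\flat(x_1)S^\flat(x_2)$ and $S^\flat(x_3)S^\flat(x_4)$ by $O(R^A/q)$. Also $S$ is real, so $\E^+|S(x)|^4\ll q^\ve+\mathfrak M$. H\"older's inequality now gives
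\begin{equation}\label{compare}
|\cB^\flat(\bx)-\cB(\bx)|+|\cB^\natural(\bx)-\cB(\bx)|\ll R^Aq^{-1/3}(1+\mathfrak M).
\end{equation}
The following is proved in Section \ref{short}. It is the only place where large weights are needed.

\begin{proposition}\label{unbal}
For $0<\eta<1$ there is $k_0$ with the following property. If $B,k_1,k_2\ge k_0$, $\bx\in(0,1]^4$ and $x_2x_3x_4\le q^{-\eta}x_1$, then $\partial_{x_1}(\cB^\flat-\widehat\cP)(\bx)\ll q^{-\eta/20}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\eta$ be small in terms of the constants in Proposition \ref{corner}, and put $R=q^{4^{18}\eta}$. Then choose $k_0$ and $B$ large in terms of $\eta$. Call $[q^{-\eta},q^\eta]^4$ the \emph{central box}.

First let $\bx\in(0,1]^4$ lie outside the central box. Follow the path $t\mapsto(\min(x_i,t))_i$ from $t=1$ to $t=q^{-2}$. Only maximal coordinates move. After a permutation, each of them satisfies the hypothesis of Proposition \ref{unbal}. At the end of the path $\cB^\flat$ is negligible, and $\widehat\cP\ll q^{-1/3}$ by \eqref{Pbound}. By \eqref{compare} and symmetry we obtain, everywhere outside the central box,
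\begin{equation}\label{outside}
\cB-\widehat\cP\ll q^{-\eta/30}(1+\mathfrak M).
\end{equation}

Next put $H=H_0H_1$. We claim that on $[1/R,R]^4$
\begin{equation}\label{killed}
H(\partial)(\cB^\natural-\widehat\cP)\ll R^Aq^{-\delta},
\end{equation}
with $A,\delta$ independent of $\eta$. The polynomial $H$ cancels the poles of each term $\cZ(e_1s_1,\dots,e_4s_4)$. Shifting to $\Re s_i=-e_i/10$ therefore bounds $H(\partial)\widehat\cP$. The Mellin transform of $\ST[\Sigma_{\mathcal V}]$ is $\cZ$ with a modified Euler factor at $q$, and it is bounded in the same way.

What remains is $\pm\cO[\Sigma_{H_1(\partial)\mathcal V_0}]$, where $\mathcal V_0=H_0(\partial)\mathcal V$. The Mellin transform of $\mathcal V_0$ is holomorphic for $\Re s_i\ge-B$. So $\mathcal V_0$ and its logarithmic derivatives are $O(\prod_i\min(z_i,1/z_i)^B)$. Split $\mathcal V_0$ dyadically. The pieces outside $[1/R,R]^4$ are negligible by a trivial estimate, and Proposition \ref{corner} bounds the others. This proves \eqref{killed}.

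The polynomial $H$ is a constant times a product of $17$ linear forms, with non-zero coefficient vectors $v_j\in\{0,\pm1\}^4$. Let $\bx$ lie in the central box. Integrate \eqref{killed} over the points with logarithm
\[\log\bx+\sum_{j=1}^{17}\tau_jv_j,\qquad0\le\tau_j\le4^j\eta\log q.\]
The result is an alternating sum of values of $\cB^\natural-\widehat\cP$ at $2^{17}$ vertices. One vertex is $\bx$. Every other vertex is at logarithmic distance at least $4\eta\log q$ from $\bx$, so it lies outside the central box. By \eqref{compare} and \eqref{outside}, we get $\mathfrak M\ll q^{-\eta/30}(1+\mathfrak M)$. Since $\mathfrak M$ is finite, the theorem follows.
\end{proof}

\subsection{Non-vanishing}
\begin{proof}[Proof of Theorem \ref{T3}]
We use a smooth mollifier, in the manner of the sieve weights of \cite[Appendix D]{GT}. Let $Y=q^\vartheta$ with $\vartheta>0$ small and fixed. Let $\psi\ge0$ be smooth and supported in $(-1,1)$, with $\psi(0)=1$. Put
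\[M=\sum_n\frac{\mu_{f,g}(n)}{\sqrt n}\psi\Big(\frac{\log n}{\log Y}\Big),\qquad\sum_n\frac{\mu_{f,g}(n)}{n^s}=\frac1{L(s,f\times g\times h)}.\]
Both $M$ and $M^2$ are combinations of the $\lambda_\ell$ with $\ell\le Y^4$, and the coefficients have total size $O(Y^A)$. So \eqref{first} and Theorem \ref{T2} apply with total error $o(1)$.

Write $\psi(t)=\int_\R\phi(\xi)e^{-(1+i\xi)t}\d\xi$ with $\phi$ Schwartz. Put $z=(1+i\xi)/\log Y$, define $z'$ likewise, and let $\cL(z)=L(1+z,h\times h)$. Take $|s|=1/(4\log Y)$ and $|s'|=1/(2\log Y)$. Up to bounded factors, each main term of $\E[\Lambda_h(s)\Lambda_h(s')M^2]$ is the integral against $\phi(\xi)\phi(\xi')$ of
\[\frac{\cL(s+s')\cL(z+z')\zeta(1+2z)\zeta(1+2z')}{\cL(s+z)\cL(s+z')\cL(s'+z)\cL(s'+z')},\]
with some choice of signs on $s,s'$. This follows by comparing Euler factors. Terms of odd degree vanish. The tensor, symmetric and exterior squares of the local parameter have expected traces $\lambda_h(p)^2$, $\lambda_h(p^2)$ and $1$. The higher terms converge absolutely because $4\theta<1$.

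Each factor in the numerator is $O(\log q)$. The reciprocal of each factor in the denominator is $O((1+|\xi|+|\xi'|)^2/\log q)$, since $\cL$ has a pole at $0$, no zeros for $\Re z\ge0$, and $|1/\cL(z)|\le\cL(\Re z)$. Hence the mollified moment is $O(1)$. Cauchy's formula gives
\[\E\big[(\Lambda_h^{(j)}(0)M)^2\big]\ll(\log q)^{2j}.\]

In the first moment the Euler product is $\zeta(1+2z)/\cL(s+z)$ times a bounded holomorphic factor. It equals $1$ at $s=z$, so for bounded $\xi$ it is $(1+o(1))(s+z)/2z$. Therefore
\[\E[\Lambda_h(s)M]=F(s)+\epsilon_hF(-s)+o(1),\qquad F(s)=\frac{\gamma_h(0)}2q^{2s}\Big(1+s\log Y\int_0^\infty\psi\Big).\]
Thus $\E[\Lambda_h^{(j)}(0)M]\gg(\log q)^j$. Since $\Lambda_h^{(j)}(0)M$ is real, Cauchy--Schwarz completes the proof.
\end{proof}

\section{Off-diagonal term}\label{off}
In this section we prove Propositions \ref{cusp} and \ref{corner} together. We call them the \emph{cuspidal} and the \emph{divisor} case. We start from the following formula, which is proved in Section \ref{local}.

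\begin{lemma}\label{trace}
Let $n,a,b,n',a',b'$ be coprime to $q$, with $(a,b)=(a',b')=1$. Put $\fa=aba'b'$, $t_1=bb'c_1$ and $t_2=aa'c_2$. Then
\begin{multline*}
\cO[\lambda(n,a,b)\lambda(n',a',b')]\\
=\frac{4\pi^2i^{k_1+k_2}}q\sum_{\substack{c_1,c_2\ge1\\t_1\equiv\pm t_2\ (q)}}\cK(n,n')\prod_{j=1}^2J_{k_j-1}\Big(\frac{4\pi\fa\sqrt{nn'}}{qt_j}\Big)+\mathcal X.
\end{multline*}
The kernel $\cK$ is a linear combination of characters $\e(\alpha n+\alpha'n')$, with coefficients of total absolute value at most $2$. If $q\nmid c_1c_2$, then
\[\cK(n,n')=\frac{S(\bar qna^2,\bar qn'a'^2;c_1)\,S(\bar qnb^2,\bar qn'b'^2;c_2)}{c_1c_2}.\]
The term $\mathcal X$ vanishes unless $na^2=n'a'^2$ or $nb^2=n'b'^2$. It satisfies $\mathcal X\ll q^{-1}(\fa\sqrt{nn'}/q^2)^j$ for $3\le j<\min(k_1,k_2)$.
\end{lemma}

In the cuspidal case we may assume that $V,V'$ are supported in $[\frac12,2]$. Indeed, a dyadic piece at $z\asymp Y$ has size $\min(Y^{1/3},Y^{-B})$ and replaces $x$ by $xY$. For (ii), the pieces with $|\log Y|$ or $|\log Y'|$ larger than a small multiple of $\log q$ are bounded by (i).

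In the divisor case put $n=n_1n_2$, $n'=n_3n_4$, $x=x_1x_2$, $x'=x_3x_4$ and $r=r'=1$. In both cases put
\[y=\frac{(ab)^2}{xq^2},\qquad y'=\frac{(a'b')^2}{x'q^2},\qquad Z=\sqrt{xx'},\qquad u_j=t_j/q.\]
In the variables $z=ny$ and $z'=n'y'$ the Bessel factor is
\[\mathcal J(z,z')=\prod_{j=1}^2J_{k_j-1}\big(4\pi Z\sqrt{zz'}/u_j\big).\]
Bounding the coefficients by $n^{\theta+\ve}$, we see that $\mathcal X$ contributes $O(q^{-1/2}Z^3(1+x+x')^A)$. This is acceptable. The rest is a constant times $q^{-1}\sum T$, where the sum runs over $(a,b,a',b',c_1,c_2)$ and $T$ denotes the inner sum over $n,n'$.

\subsection{Additive twists}
For smooth $W$ supported in a fixed compact subset of $(0,\infty)$ or $(0,\infty)^2$, respectively, define
\begin{align*}
\Phi_W(\alpha,y)&=\sum_n\frac{\lambda_h(n/r)}{\sqrt n}W(ny)\e(n\alpha)&&\text{(cuspidal)},\\
\Phi_W(\alpha,y)&=\sum_{n_1,n_2}\frac{\e(n_1n_2\alpha)}{\sqrt{n_1n_2}}\big((\partial_1-\partial_2)W\big)(\kappa n_1\sqrt y,\kappa^{-1}n_2\sqrt y)&&\text{(divisor)},
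\end{align*}
where $\kappa=\sqrt{x_2/x_1}$. Define $\Phi'_W$ likewise from the primed data.

\begin{lemma}\label{wilton}
We have $\Phi_W(\alpha,y)=r^{-1/2}\phi(\mathbf n(r\alpha)\mathbf a(ry))$ for a smooth function $\phi$ on $\mathbb X/K(1)$. It satisfies $\|\phi\|_{C^3}\ll\|W\|_{C^A}$ in the cuspidal case and $\|\phi\|_{C^3}\ll R^A\|W\|_{C^A}$ in the divisor case.
\end{lemma}

\begin{proof}
In the cuspidal case, $\phi$ is the vector with Kirillov function $W$ in the representation generated by $h$. The Lie algebra acts on the Kirillov model by differential operators. So the bound is the Sobolev inequality for cusp forms.

In the divisor case put $\Psi(z_1,z_2)=(z_1z_2)^{-1/2}((\partial_1-\partial_2)W)(\kappa z_1,z_2/\kappa)$. Let $\omega$ be the Weil representation of $\SL_2(\R)$ for the form $z_1z_2$, and take
\[\phi(g)=\sum_{v\in\Z^2}(\omega(g)\Psi)(v).\]
This is left $\SL_2(\Z)$-invariant by Poisson summation. The value $(\omega(g)\Psi)(0)$ is a multiple of $\Psi(0)$ or of some $\iint\Psi(z)\e(\beta z_1z_2)\,\d z$. Both vanish, because $\Psi$ has integral zero along each hyperbola $z_1z_2=\text{const}$. The terms with $v\ne0$, and their derivatives, are bounded on a Siegel set by a Schwartz seminorm of $\Psi$.
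\end{proof}

\subsection{Truncation}
Let $u_-\le u_+$ be $u_1,u_2$ in order, and put $X_j=Z/u_j$. For a function $U$ on a fixed compact subset of $\R^2$ we have $\|\widehat U\|_1^2\ll\|U\|_\infty\|U\|_{C^2}$. So, after a smooth cutoff, $\mathcal J$ has a Fourier transform of $L^1$-norm
\[\ll(1+X_1+X_2)\prod_{j}\min(X_j^3,X_j^{-1/2})\ll(Z^{1/2}+Z^{7/2})\,u_-^{-1/2}(1+u_+)^{-3}.\]
For the last step note that either $u_1=u_2$ or $u_+\ge\frac12$. Expand $\mathcal J$, $\cK$ and the condition $q\nmid nn'$ in additive characters. Lemma \ref{wilton} gives
\begin{equation}\label{trivial}
T\ll(Z^{1/2}+Z^{7/2})\,\fa^{-1}u_-^{-1/2}(1+u_+)^{-3},
\end{equation}
with an extra factor $R^A$ in the divisor case. Each pair $(t_1,t_2)$ arises $O((t_1t_2)^\ve)$ times. Summing over $t_1\equiv\pm t_2\pmod q$ gives $q^{-1}\sum|T|\ll q^\ve(Z^{1/2}+Z^{7/2})$ in the cuspidal case. This proves Proposition \ref{cusp}(i).

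From now on, in the cuspidal case $T$ includes the operator $\partial_x-\partial_{x'}$. The bound \eqref{trivial} still holds. Let $P\ge R$ be a small fixed power of $q$. The terms with $q\mid c_1c_2$ contribute $O(R^Aq^{-1+\ve})$. For the other terms write
\[t_1\mp t_2=qc,\qquad N=2rr'\fa\max(1,|c|),\qquad c_j=d_jm_j.\]
Here $m_j$ is the product of the primes that divide $c_j$ exactly once and do not divide $N$. Call a term \emph{principal} if
\[\fa\le P,\qquad P^{-1}\le u_1,u_2\le P,\qquad d_1,d_2\le P^{15}.\]
By \eqref{trivial}, the terms that violate one of the first two conditions contribute $O(R^Aq^\ve P^{-1/2})$. The same holds for the third. Indeed, there are $O(P^{2+\ve})$ choices of the sign and of $c,a,b,a',b'$, and for each of them either $c_j$ determines the other. Each possible $d_j$ is a powerful number times a divisor of $N^\infty$, so $\sum d_j^{-3/5}\ll q^\ve$. Hence only $O(q^{1+\ve}P^{-5})$ values $c_j\le qP$ have $d_j>P^{15}$.

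Both propositions now follow from the next lemma, on taking $P$ to be a small enough power of $q$.

\begin{lemma}\label{principal}
Every principal term satisfies $T\ll P^Aq^{-1/25}$.
\end{lemma}

\subsection{Combining the Kloosterman sums}
Put $d=d_1d_2$. By twisted multiplicativity, $\cK$ is a combination of characters $\e((vn+v'n')/d)$, of total mass at most $1$, times
\begin{equation}\label{two}
\frac{S\big(n,(aa'\overline{qd_1})^2n';m_1\big)}{m_1}\cdot\frac{S\big(n,(bb'\overline{qd_2})^2n';m_2\big)}{m_2}.
\end{equation}

Suppose that $c\ne0$. Then $(c_1,c_2)\mid c$, so $m_1,m_2,d$ are pairwise coprime. The equation $bb'c_1\mp aa'c_2=qc$ gives
\[aa'\overline{qd_1}\equiv\mp c\,\overline{dm_2}\pmod{m_1},\qquad bb'\overline{qd_2}\equiv c\,\overline{dm_1}\pmod{m_2}.\]
So \eqref{two} equals $S(n,c^2\bar d^2n';m)/m$, where $m=m_1m_2=q^2P^{O(1)}$.

Suppose that $c=0$. Then $m_1=m_2=:m=qP^{O(1)}$ and $bb'd_1=aa'd_2$. So \eqref{two} equals $S(n,\tau n';m)^2/m^2$ for a unit $\tau$. In both cases $m$ is odd, squarefree and coprime to $qdN$.

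The operators $\partial_z-\partial_{z'}$ and $H_1(\partial)$ commute with multiplication by $\mathcal J$, which depends only on the product of the variables. Keeping these operators outside, we separate the primed from the unprimed variables by Fourier inversion, at a cost of $P^A$. Opening the Kloosterman sums expresses $T$ through products of two sums of the form $\Phi,\Phi'$.

We may drop the condition $q\nmid nn'$. Indeed, by Parseval, the part of $\Phi(\xi/m+v/d,y)$ with $q\mid n$ has mean square over $\xi\bmod m$ at most
\[P^A(1+q/m)\,q^{-1+4\theta+\ve}\ll P^Aq^{-1/2}.\]
Each $\xi$ occurs with total weight at most $1/m$, and the other factor is $O(P^A)$.

\subsection{The terms with $c\neq0$}
Here the operator $\partial_x-\partial_{x'}$, or the factor $\partial_1+\partial_2-\partial_3-\partial_4$ of $H_1(\partial)$, acts as a multiple of $\partial_y-\partial_{y'}$. So Lemma \ref{principal} follows from Lemma \ref{wilton} and the next lemma with $\beta=rr'c^2/d^2$. The lemma is a form of the equidistribution of Hecke points \cite{COU}; compare \cite{BSY} for primitive points on horocycles.

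\begin{lemma}
Let $\phi,\phi'$ be smooth functions on $\mathbb X/K(1)$. Let $\beta=\beta_1/\beta_2$ with positive integers $\beta_1,\beta_2$, and let $m$ be squarefree and coprime to $d\beta_1\beta_2$. Suppose that $Q$ bounds $d\beta_1\beta_2$, $(my)^{\pm1}$, $(my')^{\pm1}$, $\|\phi\|_{C^3}$ and $\|\phi'\|_{C^3}$. Then for integers $v,v'$
\[(\partial_y-\partial_{y'})\frac1m\sums_{\xi\bmod m}\phi\Big(\mathbf n\Big(\frac\xi m+\frac vd\Big)\mathbf a(y)\Big)\phi'\Big(\mathbf n\Big(\frac{\xi'}m+\frac{v'}d\Big)\mathbf a(y')\Big)\ll Q^Am^{-1/3},\]
where $\xi\xi'\equiv\beta\pmod m$.
\end{lemma}

\begin{proof}
Move the rational unipotent matrices to the finite places by left invariance. Then multiply the argument of $\phi$ on the left by $\mathbf a(m)$, and that of $\phi'$ by $\sm0\beta m0$. At $p\mid m$ we have
\[\mathbf a(m)\mathbf n(-\xi/m)=\sm m{-\xi}01,\qquad\sm0\beta m0\,\mathbf n\big(-\tfrac\beta{\xi m}\big)=\sm m{-\xi}01\sm\xi0m{-\beta/\xi},\]
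and the last matrix lies in $\mathrm G(\Z_p)$. So the summand is $\Xi(g_\xi)$, where $g_\xi$ equals $\sm m{-\xi}01$ at $p\mid m$ and $1$ elsewhere, and
\[\Xi(g)=\phi\big(g\,\mathbf a(my)_\infty\,g_1\big)\,\phi'\big(g\,\mathbf a(\beta/my')_\infty\sm0110_\infty g_2\big).\]
The elements $g_1,g_2$ are supported at the primes dividing $d\beta_1\beta_2$ and do not depend on $\xi,y,y'$.

The function $\Xi_1=(\partial_y-\partial_{y'})\Xi$ is the Lie derivative of $\Xi$ along the diagonal subgroup. It is therefore orthogonal to all one-dimensional automorphic representations. It is invariant under $K((d\beta_1\beta_2)^2)$, and $\|\Xi_1\|_{C^2}\ll Q^A$. For $l\mid m$ let $T_l$ be the unnormalised Hecke operator. Its $L^2$-norm on the complement of the one-dimensional representations is $O(l^{1/2+\theta+\ve})$. The Sobolev inequality gives
\[T_l\Xi_1(g)\ll Q^A\,\mathrm{ht}(g)^{1/2}\,l^{1/2+\theta+\ve},\]
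where $\mathrm{ht}(g)$ is the height of $g$ in the cusp of the modular surface.

The cosets $\sm p{-\xi}01\mathrm G(\Z_p)$ with $p\nmid\xi$ are all the cosets of $T_p$ except those of $\mathbf a(p)^{\pm1}$. Hence
\[\sums_{\xi\bmod m}\Xi_1(g_\xi)=\sum_{l_1l_2l_3=m}\mu(l_1l_2)\,T_{l_3}\Xi_1(g_{l_1,l_2}),\]
where $g_{l_1,l_2}$ lies over the point $il_2/l_1$ and so has height at most $l_1l_2$. The sum is $O(Q^Am^{1/2+\theta+\ve})$.
\end{proof}

\subsection{The terms with $c=0$}
Here we must bound
\begin{equation}\label{zero}
\frac1{m^2}\sum_{\xi,\xi'\bmod m}N_m(\xi,\xi')\,\Phi\Big(\frac\xi m+\frac vd,y\Big)\Phi'\Big(\frac{\tau\xi'}m+\frac{v'}d,y'\Big),
\end{equation}
where $N_m(\xi,\xi')$ counts the pairs of units modulo $m$ with sum $\xi$ and sum of inverses $\xi'$. Solving a quadratic equation shows that for an odd prime $p$
\[\frac{N_p(\xi,\xi')}p=\mathbf 1_{\xi=\xi'=0}+\frac1p+E_p(\xi,\xi'),\qquad pE_p(\xi,\xi')=\Big(\frac{\xi\xi'(\xi\xi'-4)}p\Big)-\mathbf 1_{\xi=0}-\mathbf 1_{\xi'=0}.\]
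The non-zero singular values of the matrix of Legendre symbols are absolute values of Jacobi sums. So $E_p$ has operator norm at most $3p^{-1/2}$.

Take the tensor product over $p\mid m$. This splits \eqref{zero} into terms indexed by $m=l_1l_2l_3$, according to the summand chosen at each prime. Averaging over $\xi\bmod l_2$ restricts $\Phi$ to the subsum $\Phi_{l_2}$ over $l_2\mid n$. So each term is
\begin{equation}\label{tensor}
\ll m^\ve\,l_1^{-1}l_3^{-1/2}\max|\Phi_{l_2}(\alpha,y)|\max|\Phi'_{l_2}(\alpha',y')|,
\end{equation}
where the denominators of $\alpha,\alpha'$ divide $dl_3$.

In the cuspidal case, \eqref{hecke} and Lemma \ref{wilton} give $\Phi_{l_2},\Phi'_{l_2}\ll P^Al_2^{-1/2+\theta+\ve}$. So \eqref{zero} is $O(P^Am^{-1/2+\ve})$.

In the divisor case $\Phi_{l_2}$ is an average of values of $\Phi$, so it is $O(P^A)$. By \eqref{tensor} we may assume that $l_1l_3\le q^{1/10}$. Since $l_2$ is squarefree,
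\[\mathbf 1_{l_2\mid n_1n_2}=\sum_{j_1j_2j_3=l_2}\mu(j_3)\mathbf 1_{j_1j_3\mid n_1}\mathbf 1_{j_2j_3\mid n_2}.\]
Both $n_1$ and $n_2$ have size $qP^{O(1)}$. A term with $j_3>q^{1/5}$ contributes $O(P^Al_1l_3/j_3)=O(P^Aq^{-1/10})$ to $\Phi_{l_2}$, by counting. Otherwise choose $i\in\{1,2\}$ with $j_i\le\sqrt m$. The arithmetic part of the summand has period at most $P^Aq^{4/5}$ in $n_i$. By Poisson summation we may replace the sum over $n_i$ by its zero frequency.

Treat $\Phi'_{l_2}$ in the same way and undo the separation of variables. Up to $O(P^Aq^{-1/10+\ve})$, we are left with a linear combination of integrals
\[\iint H_1(\partial)(W\mathcal J)(z_1,\dots,z_4)\,\frac{\d z_i\,\d z_j}{\sqrt{z_iz_j}},\qquad i\in\{1,2\},\quad j\in\{3,4\},\]
with the other two variables fixed. They vanish, because $H_1(\partial)$ has the factor $\partial_i-\partial_j$. This completes the proof of Lemma \ref{principal}, and of Propositions \ref{cusp} and \ref{corner}.\qed

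\section{The range with a short length}\label{short}
\begin{proof}[Proof of Proposition \ref{unbal}]
Put $N_1=qx_1$. The sum $\partial_{x_1}S^\flat(x_1)$ has a weight $V_1(n/N_1)$ with Mellin transform $s\gamma(s)\zeta(1+2s)$. This is holomorphic for $\Re s\ge-B$. With negligible error we restrict $n$ smoothly to $q^{-\eta/10}\le n/N_1\le q^{\eta/10}$.

By the Hecke relations,
\[S^\flat(x_2)S^\flat(x_3)S^\flat(x_4)=\sumf_{n',a',b'}C(n',a',b')\lambda(n',a',b'),\qquad\sum|C|\ll q^{(3-\eta)/2+\ve}.\]
The least common multiple $n'a'^2b'^2$ of the two indices divides the product of the three summation variables. So we may assume that it is at most $q^{3+\eta/10}x_2x_3x_4$. Apply Lemma \ref{trace} with $a=b=1$. We have
\[\fa\sqrt{nn'}/q\le N_1q^{-2\eta/5}.\]
Since the weights are large, $\mathcal X$ is negligible, and so are the terms with $\max(t_1,t_2)>N_1q^{-\eta/4}$. In the remaining terms the congruence forces $t_1=t_2=:t$.

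We add back the $O(q^{\eta/10})$ values of $n$ divisible by $q$. For these $(n,c_j)\le q^{\eta/10}$, so by Weil's bound the cost is $O(q^{-3/2+\eta/5+\ve}\sum|C|)=O(q^{-\eta/4})$.

The kernel $\cK$ has period $t$ in $n$. The smooth weight, including the Bessel functions, varies on a scale $\gg tq^{\eta/10}$. So only the zero frequency survives Poisson summation. The mean of $\cK$ over $n$ is zero unless $c_1=c_2=:c$. In that case $a'=b'=1$, and the mean is $\varphi(c)/c^2$. Removing the truncations, we find that the off-diagonal coefficient of $C(n',1,1)$ is
\begin{equation}\label{zerofreq}
\frac{4\pi^2i^{k_1+k_2}}q\sum_{c\ge1}\frac{\varphi(c)}{c^2}\int_0^\infty V_1\Big(\frac n{N_1}\Big)\prod_{j=1}^2J_{k_j-1}\Big(\frac{4\pi\sqrt{nn'}}{qc}\Big)\frac{\d n}{\sqrt n}.
\end{equation}

Insert the Mellin integral for $V_1$ on $\Re s=1$. The sum over $c$ gives $\zeta(2s)/\zeta(1+2s)$. The Weber--Schafheitlin formula \cite[\S13.41]{Wat} and the reflection formula give
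\[\int_0^\infty J_{k_1-1}(u)J_{k_2-1}(u)u^{-2s}\d u=i^{k_1-k_2}\frac{\Gamma(2s)\cos\pi s}{2^{2s}\pi(2\pi)^{4s}}\,\frac{\gamma(-s)}{\gamma(s)}.\]
By the functional equation of $\zeta$, \eqref{zerofreq} equals $\int sF(-s)x_1^s\,\d s$, where
\[F(s)=q^s\gamma(s)\zeta(1+2s)n'^{-1/2-s}.\]
The diagonal coefficient of $C(n',1,1)$ is $\int sF(s)x_1^s\,\d s$. Move both integrals to $\Re s=0$ and sum over $n'$. Restoring the Euler factor at $q$ costs $O(q^{-1/2})$. We obtain
\[\partial_{x_1}\cB^\flat(\bx)=\sum_{e_1=\pm1}\int s_1\cZ(e_1s_1,s_2,s_3,s_4)\prod_ix_i^{s_i}\,\d\bs+O(q^{-\eta/4})\]
on the lines $\Re\bs=(0,\ve,2\ve,3\ve)$.

These are two of the sixteen terms of $\partial_{x_1}\widehat\cP$. Each of the others has $e_2+e_3+e_4\le1$. Its integrand is holomorphic for $|\Re s_1|<\Re s_2<\Re s_3<\Re s_4<\frac15$. Shift the lines by $\frac1{10}(-e_1,1,1,1)$. The term is then
\[\ll q^{(e_2+e_3+e_4-1)/10+O(\ve)}\,(x_2x_3x_4/x_1)^{1/10}\ll q^{-\eta/20}.\qedhere\]
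\end{proof}

\section{Local types and the trace formula}\label{local}
Petersson formulae for a prescribed local representation are developed in \cite{Hu,HPY}. We derive the depth zero case in a form that can be summed over the types.

\begin{proof}[Proof of Lemma \ref{trace}]
Let $\rho$ be an irreducible unitary representation of $\mathrm G(\mathbb F_q)$ of dimension greater than one. Let $\mathrm N$ be the upper unipotent subgroup, and put $\psi(\mathbf n(x))=\e(x/q)$. Let $w_1$ be a unit vector in the $\psi$-eigenline. For $q\nmid M$ the vector $w_M=\rho(\mathbf a(M))^{-1}w_1$ spans the $\psi^M$-eigenline.

Consider the holomorphic cusp forms $F$ of weight $k$ with values in $\rho$ that satisfy $F|_k\gamma=\rho(\gamma)F$ for $\gamma\in\SL_2(\Z)$. By strong approximation and Section \ref{reps}, they have an orthogonal Hecke basis indexed by the newforms $f$ with $\rho_f\simeq\rho$. For $q\nmid M$, the coefficient of $\e(Mz/q)$ in $F$ is $c_F\lambda_f(M)M^{(k-1)/2}w_M$.

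The average over $\SL_2(\mathbb F_q)$ of the projection onto the span of the $w_M$ commutes with $\mathrm G(\mathbb F_q)$. So it is the scalar $(q-1)/\dim\rho$. Rankin's theorem, applied to the coordinates of $F$, gives
\[|c_F|^2\Big(1-\frac1q\Big)\frac{L^{(q)}(1,\Ad f)}{\zeta^{(q)}(2)}=\frac{q-1}{\dim\rho}\cdot\frac3\pi\,\frac{(4\pi/q)^k}{\Gamma(k)}\|F\|^2.\]
Hence $\Gamma(k-1)(q/4\pi)^{k-1}|c_F|^2/\|F\|^2$ is the weight $\omega_f$ of \eqref{weight}. The usual computation of the Fourier coefficients of Poincar\'e series \cite[\S14.2]{IK}, with seed $w_M\e(Mz/q)$, gives for $q\nmid MM'$
\[\sum_{\rho_f\simeq\rho}\omega_f\lambda_f(M)\lambda_f(M')=\mathbf 1_{M=M'}+2\pi i^{-k}\sum_{c\ge1}\frac{S_\rho(M,M';c)}cJ_{k-1}\Big(\frac{4\pi\sqrt{MM'}}{qc}\Big).\]
Here
\[S_\rho(M,M';c)=\sum_\gamma\langle w_M,\rho(\gamma)w_{M'}\rangle\,\e\Big(\frac{M\alpha+M'\alpha'}{qc}\Big),\]
and $\gamma=\sm\alpha*c{\alpha'}\in\SL_2(\Z)$ runs over representatives with $\alpha,\alpha'$ taken modulo $c$.

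If $q\nmid c$, the Bruhat decomposition modulo $q$ and additive reciprocity give
\[S_\rho(M,M';c)=S(\bar qM,\bar qM';c)\,\overline{j_\rho(\sigma_{MM'\bar c^2})},\]
where $j_\rho(g)=\langle\rho(g)w_1,w_1\rangle$ and $\sigma_x=\sm0{-x}10$. If $q\mid c$, then $\gamma$ is triangular modulo $q$. Its summand is then $\mathbf 1_{M\equiv M'\alpha'^2\ (q)}$ times an additive character of $(M,M')$, and it does not depend on $\rho$. In particular $|S_\rho|\le2c/q$ in this case.

The representation induced from $\psi$ has dimension $q^2-1$ and contains each $\rho$ once. With $p_\rho=\dim\rho/(q^2-1)$, this gives $\sum_\rho p_\rho j_\rho=\psi\mathbf 1_{\mathrm N}$. Since the $\psi$-eigenspace of $\rho$ is a line, we also have
\[j_\rho(g)\overline{j_\rho(g')}=\frac1q\sum_{u\in\mathrm N}\overline{\psi(u)}\,j_\rho(gug'^{-1}).\]
The matrix $\sigma_xu\sigma_{x'}^{-1}$ lies in $\mathrm N$ only if $u=1$ and $x=x'$. Therefore
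\[\sum_\rho p_\rho=1,\qquad\sum_\rho p_\rho j_\rho(\sigma_x)=0,\qquad\sum_\rho p_\rho j_\rho(\sigma_x)\overline{j_\rho(\sigma_{x'})}=\frac{\mathbf 1_{x=x'}}q.\]

Multiply the formula for $f$ at $(na^2,n'a'^2)$ by the conjugate of the formula for $g$ at $(nb^2,n'b'^2)$, and sum with weights $p_\rho$. The product of the two diagonal terms is the Sato--Tate expectation. A term with $q\nmid c_1$ survives only against a term with $q\nmid c_2$ and $aa'c_2\equiv\pm bb'c_1\pmod q$, and conversely. These terms give the stated kernel. The products of a diagonal term with the terms having $q\mid c_j$ form $\mathcal X$. Its bound follows from $|S_\rho|\le2c/q$.

Finally, let $q$ divide both $c_1$ and $c_2$. Then $\cK$ is $q/c_1c_2$ times the product of the first sum $S_\rho$ and the conjugate of the second. Only pairs of matrices with $a'b\alpha_1'\equiv\pm ab'\alpha_2'\pmod q$ contribute, and there are at most $2c_1c_2/q$ of them. Each pair gives an additive character of $(n,n')$ times the indicator of one linear congruence modulo $q$. That indicator is an average of additive characters. So the total mass is at most $2$.
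\end{proof}

\end{document}
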